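\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{introA}{Theorem \ref{thm:handlebody}}
\newtheorem*{introB}{Theorem \ref{thm:main}}
\newtheorem*{introC}{Theorem \ref{thm:sharp}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\BDiff}{B\!\operatorname{Diff}}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\Mob}{\textnormal{M\"ob}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\ttimes}{\mathbin{\widetilde{\times}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\W}{\mathcal{W}}
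\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}

\title{A Laudenbach--Po\'enaru theorem for smooth families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth bundle with fiber $\#_pS^2\times S^1$ or $\#_pS^2\ttimes S^1$ is the fiberwise boundary of a smooth bundle of 4-dimensional handlebodies. This was known for bundles over the circle, and in the topological category for orientable fibers. We prove the same for every 4-dimensional compression body, orientable or not, whose negative boundary is irreducible. Among compression bodies with closed positive boundary, these and the products are the only ones over which all diffeomorphisms of the positive boundary extend.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns smooth families of 4-dimensional handlebodies. By a \emph{handlebody} we mean a compact connected 4-manifold $Y$ built from 0- and 1-handles, so that $Y$ is $\natural_pB^3\times S^1$ or $\natural_pB^3\ttimes S^1$. Every diffeomorphism of $\partial Y$ extends over $Y$. This is due to Laudenbach and Po\'enaru \cite{LP} when $Y$ is orientable, and was proved by Miller and Naylor \cite{MN} when it is not. It is the reason that Kirby diagrams and trisection diagrams determine closed 4-manifolds.

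In the language of bundles, these theorems say that a $\partial Y$-bundle over the circle bounds a $Y$-bundle. Over a base of higher dimension the extensions have to be chosen coherently. Boyd, Bregman and Steinebrunner \cite{BBSext} showed that this can be done with homeomorphisms when $Y$ is orientable. They point out that a smooth version would be the natural one for Kirby diagrams and trisections. We prove the smooth version, with no hypothesis on orientability.

\begin{introA}
For every handlebody $Y$, the restriction map $\BDiff(Y)\to\BDiff(\partial Y)$ has a section.
\end{introA}

This is a case of a theorem about all compact connected 3-manifolds. A \emph{compression body} $W$ is built from a product $N\times I$ by adding 0- and 1-handles on one side. The untouched copy of $N$ is its negative boundary $\partial_-W$, and the other side becomes its positive boundary $\partial_+W$; see Definition \ref{def:cb}. By the prime decomposition, every compact connected 3-manifold is the positive boundary of a compression body with $N$ irreducible.

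\begin{introB}
Let $W$ be a compression body with $\partial_-W$ irreducible. Then the restriction map $\BDiff(W)\to\BDiff(\partial_+W)$ has a section.
\end{introB}

The hypothesis is sharp, even for single diffeomorphisms.

\begin{introC}
Let $W$ be a compression body, and suppose that no boundary component of $\partial_+W$ is a sphere or a projective plane. The following are equivalent.
\begin{enumerate}
\item The map $\BDiff(W)\to\BDiff(\partial_+W)$ has a section.
\item Every diffeomorphism of $\partial_+W$ extends over $W$.
\item Either $\partial_-W$ is irreducible or $W\cong\partial_+W\times I$.
\end{enumerate}
\end{introC}

Single diffeomorphisms of orientable compression bodies were studied by Oertel \cite{Oertel}, for the compression body associated to a prime decomposition, and by Moussard \cite{Moussard}, who proved that they extend when $\partial_-W$ is a thickened surface. Meier and Scott \cite{MS} generalized \cite{LP} in another direction, to finite group actions; we do not treat group actions here.

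Here are some consequences of Theorem \ref{thm:main} and its proof.
\begin{enumerate}
\item The surjection $\pi_0\Diff(Y)\to\pi_0\Diff(\partial Y)$ splits, as do the corresponding maps of higher homotopy groups.
\item Let $X_{(2)}$ be the union of the handles of index at most two in a closed 4-manifold $X$. Every smooth $X_{(2)}$-bundle closes up to a smooth $X$-bundle. The same holds for a neighborhood of the spine of a trisection.
\item A family of unlinks in a $\partial Y$-bundle bounds a family of boundary-parallel disks in some $Y$-bundle.
\item Every $\partial Y$-bundle is the conformal boundary of a family of complete hyperbolic 4-manifolds.
\end{enumerate}
One cannot ask for the section to come from a homomorphism $\Diff(\partial Y)\to\Diff(Y)$ that extends each diffeomorphism. Ghys \cite{Ghys} showed that none exists for $Y=B^4$; see also \cite{CM}. Nor is the restriction map an equivalence in general \cite{Watanabe,BG}.

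As in \cite{BBSext}, we cut the fibers along systems of spheres and fill in the pieces. The proof in \cite{BBSext} makes the fillings coherent with the Alexander trick, whose smooth analogue is false in dimension four \cite{Watanabe}. We use M\"obius geometry instead. A M\"obius structure on $S^3$ has a canonical filling, namely compactified hyperbolic 4-space, in which disjoint round spheres bound canonical disjoint 3-balls. Adding or forgetting a round sphere therefore does not change the filling. By Hatcher's proof of the Smale conjecture, the required structures form contractible spaces. No information about $\Diff(B^4)$ is needed.

\subsection*{Organization}
\begin{enumerate}
\item[\S\ref{sec:background}:] We fix conventions and recall the facts we use about embeddings and sphere systems.
\item[\S\ref{sec:patchwork}:] We construct mutually disjoint local families of sphere systems in a 3-manifold bundle.
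\item[\S\ref{sec:main}:] We prove Theorems \ref{thm:main} and \ref{thm:handlebody}, and deduce the consequences listed above.
\item[\S\ref{sec:sharp}:] We prove Theorem \ref{thm:sharp}.
\end{enumerate}

\section{Background: compression bodies and sphere systems}\label{sec:background}

Manifolds are smooth and compact, and need not be orientable. Spaces of smooth maps carry the $C^\infty$ topology. The structure group of a \emph{bundle} is the diffeomorphism group of the fiber, and a \emph{family} of maps is required to be continuous in local trivializations. A \emph{section} of a map of classifying spaces is a right inverse up to homotopy. A 3-manifold, possibly empty or disconnected, is \emph{irreducible} if every 2-sphere in its interior bounds a ball.

\begin{definition}\label{def:cb}
Let $N$ be a 3-manifold, possibly empty or disconnected, with no component diffeomorphic to $S^3$. A \emph{compression body} is a connected 4-manifold $W$ obtained from the disjoint union of $N\times I$ and some 0-handles by attaching 1-handles. The feet of the 1-handles lie in $\Int N\times\{0\}$ and in the boundaries of the 0-handles. We set $\partial_-W=N\times\{1\}$ and call $\partial N\times I$ the \emph{vertical boundary}. The closure of the rest of $\partial W$ is $\partial_+W$. We write $\Diff(W)$ for the group of diffeomorphisms that preserve $\partial_+W$ and have the form $f\times\id$ on the vertical boundary.
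\end{definition}

Handlebodies are the case $N=\emptyset$. We rely on the following two theorems.

\begin{theorem}[\cite{Palais,Cerf}]\label{thm:isotopy}
If $K$ is a compact submanifold of $Q$, then restriction from $\Diff(Q)$ to the space of embeddings of $K$ in $Q$ is a locally trivial fibration. Corners are allowed, provided that the embeddings meet the faces of $Q$ in the same way as the inclusion does.
\end{theorem}

Thus a family of embeddings into the fibers of a bundle is constant in suitable local trivializations, and in a global one if the base is a simplex. In particular, cutting and gluing along such families takes bundles to bundles.

\begin{theorem}[\cite{Hatcher83}]\label{thm:smale}
The inclusion $O(4)\to\Diff(S^3)$ is a homotopy equivalence. Equivalently, the group of diffeomorphisms of $S^3$ that fix a closed ball pointwise is contractible.
\end{theorem}

From now on $M$ is a connected 3-manifold.

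\begin{definition}
A \emph{sphere system} is a nonempty finite union $T$ of disjoint 2-spheres in $\Int M$. Parallel spheres and spheres bounding balls are allowed. Let $M_T$ be the result of cutting $M$ along $T$ and capping the new boundary spheres with balls. We call $T$ \emph{complete} if $M_T$ is irreducible.
\end{definition}

Complete systems exist by the prime decomposition \cite[Chapter 3]{Hempel}.

\begin{lemma}\label{lem:complete}
Let $T$ be complete. Then every sphere system containing $T$ is complete. So is the result of compressing $T$ along a disk $D\subset\Int M$ with $D\cap T=\partial D$.
\end{lemma}

\begin{proof}
A sphere disjoint from $T$ bounds a ball in $M_T$, so adding it to $T$ only adds a copy of $S^3$ to $M_T$. This proves the first claim.

Suppose that the compression replaces $S\subset T$ by $S_1$ and $S_2$. We can place these off $T$ so that $S,S_1,S_2$ cobound a three-times punctured 3-sphere. The system $T\cup S_1\cup S_2$ is complete. Deleting $S$ from it takes the connected sum of a component $S^3$ with a different component, and so preserves completeness.
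\end{proof}

To make capping canonical we use standard models. Let
\[
\HH=\{x\in\R^4:x_4\ge0\}\cup\{\infty\}\subset S^4,
\]
a smooth 4-ball with boundary $S^3=\R^3\cup\{\infty\}$. Let $\Mob$ be the group of M\"obius transformations that preserve $\HH$, including those that reverse orientation. It contains the inversion $\iota(x)=x/|x|^2$. Put
\[
\bB=\{x\in\HH:|x|\le2\},\qquad \bA=\{x\in\HH:\tfrac12\le|x|\le2\},\qquad B=\bB\cap S^3,\qquad A=\bA\cap S^3.
\]
An embedding $B\to S^3$ or $\bB\to\HH$ is \emph{M\"obius} if it is the restriction of an element of $\Mob$. That element is unique and depends continuously on the embedding. Hence a M\"obius embedding of $B$ extends uniquely to one of $\bB$, its \emph{Poincar\'e extension}. The image of the extension is the closed hyperbolic half-space spanned by a round ball, so disjoint M\"obius embeddings of $B$ have disjoint extensions.

\begin{definition}\label{def:thick}
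A \emph{thick system} is a nonempty finite collection $\phi=\{\phi_e\}$ of disjoint embeddings $A\to\Int M$ whose \emph{middle spheres} $\phi_e(\{|x|=1\})$ form a complete system. Define $M_\phi$ by deleting the middle spheres and adding, for each $e$, two balls $\beta_e^\pm\colon B\to M_\phi$, glued by
\begin{equation}\label{eq:cap}
\beta_e^+(x)=\phi_e(x),\qquad \beta_e^-(x)=\phi_e(\iota x)\qquad(1<|x|\le2).
\end{equation}
We call the $\beta_e^\pm$ the \emph{caps}.
\end{definition}

The caps are disjoint, and every component of $M_\phi$ contains at least one. Completeness is part of the definition of a thick system.

\section{Sphere systems in families}\label{sec:patchwork}

A bundle need not contain a global family of thick systems. In this section we find local families that are disjoint where they overlap. The argument is the sphere surgery of Hatcher \cite{Hatcher81,Hatcher95}, and the result is a form of the contractibility of the space of separating systems, proved for orientable manifolds in \cite{BBSfin}. We include a proof, which does not use orientations.

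\begin{definition}
Let $E\to Z$ be an $M$-bundle over a locally finite simplicial complex. A \emph{patchwork} consists of a locally finite cover $\{Z_j\}_{j\in J}$ of $Z$ by closed subpolyhedra, and a family $\phi_j$ of thick systems over each $Z_j$. We require that $\phi_j(z)$ and $\phi_l(z)$ have disjoint images whenever $j\ne l$ and $z\in Z_j\cap Z_l$.
\end{definition}

\begin{proposition}\label{prop:patchwork}
Let $E\to\Delta$ be an $M$-bundle over a $k$-simplex. Every patchwork over $\partial\Delta$ is the restriction of a patchwork over $\Delta$.
\end{proposition}

\begin{proof}
If $k=0$, choose any thick system. Let $k\ge1$, write $E=\Delta\times M$, and let $(Z_j,\phi_j)$ be the given patchwork.

By a \emph{thin patchwork} over a compact polyhedron we mean a finite cover by compact subpolyhedra $C_a$, together with one complete sphere system $T_a\subset M$ for each $a$, such that $T_a\cap T_b=\emptyset$ whenever $a\ne b$ and $C_a\cap C_b\neq\emptyset$.

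\medskip\noindent{\bf Step 1: passing to constant systems.}
Fix a Riemannian metric on $M$, and let $K_j(z)$ be the image of $\phi_j(z)$. By compactness there is an $\epsilon>0$ with the following two properties.
\begin{itemize}
\item If $j\ne l$ and $z\in Z_j\cap Z_l$, then $d(K_j(z),K_l(z))>(4k+2)\epsilon$.
\item If $0<s\le2k\epsilon$, then the points at distance $s$ from $K_j(z)$ form a sphere system, consisting of two parallel copies of each middle sphere of $\phi_j(z)$.
\end{itemize}
Since $\dim Z_j\le k-1$, we can cover $Z_j$ by finitely many arbitrarily small compact subpolyhedra $C_a\subset Z_j$, with colors $c(a)\in\{1,\dots,k\}$, so that distinct sets of the same color are disjoint. For instance, triangulate $Z_j$ finely, take the closed stars of the barycenters in the second barycentric subdivision, and color by dimension. Make the sets so small that $K_j(z)$ and $K_j(z')$ have Hausdorff distance less than $\epsilon$ for all $z,z'\in C_a$. Choose $z_a\in C_a$ and put
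\[
T_a=\{p\in M: d(p,K_j(z_a))=2c(a)\epsilon\}.
\]
This system is complete by Lemma \ref{lem:complete}. For $z\in C_a$ and $p\in T_a$ we have
\[
(2c(a)-1)\epsilon<d(p,K_j(z))<(2c(a)+1)\epsilon .
\]
It follows that the pairs $(C_a,T_a)$, taken over all $j$, form a thin patchwork over $\partial\Delta$. It also follows that $T_a\cap K_l(z)=\emptyset$ for all $l$ and all $z\in C_a\cap Z_l$.

\medskip\noindent{\bf Step 2: surgery.}
Choose a complete system $T_*$ transverse to every $T_a$, and suppose that it meets some $T_a$. Among the finitely many disks in $T_*$ bounded by a circle of some $T_a\cap T_*$, choose one, $D$, that is minimal under inclusion. Say $\partial D\subset T_a$. Call $b\ne a$ a \emph{neighbor} of $a$ if $C_b\cap C_a\ne\emptyset$. Another circle of $T_a\cap T_*$, or a circle of $T_b\cap T_*$ for a neighbor $b$, is disjoint from $\partial D$. By minimality it is disjoint from $D$. So $D\cap T_a=\partial D$, and $D\cap T_b=\emptyset$ for every neighbor $b$.

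Push $T_a$ slightly off itself, moving the sphere that contains $\partial D$ toward $D$, and compress it along what is left of $D$. The resulting system $T_a'$ is complete by Lemma \ref{lem:complete}. It misses $T_a$. It lies close to $T_a\cup D$, so it misses $T_b$ for every neighbor $b$. It is transverse to $T_*$ and meets it in one circle fewer than $T_a$ does. The pairs
\[
(C_a\times[0,\tfrac12],T_a),\qquad(C_a\times[\tfrac12,1],T_a'),\qquad(C_b\times[0,1],T_b)\quad(b\ne a)
\]
form a thin patchwork over $\partial\Delta\times[0,1]$, along which $T_a$ is replaced by $T_a'$.

Repeat this finitely many times and concatenate. We obtain a thin patchwork over $\partial\Delta\times[1,2]$ that starts at the one from Step 1 and ends at one whose systems all miss $T_*$.

\medskip\noindent{\bf Step 3: assembly.}
Write $\Delta$ as the union of a collar $\partial\Delta\times[0,2]$, with $\partial\Delta=\partial\Delta\times\{0\}$, and a smaller simplex $\Delta'$. Use $(Z_j\times[0,1],\phi_j)$ on the first half of the collar, the thin patchwork from Step 2 on the second half, and $(\Delta',T_*)$ on the rest. Finally, thicken each of the finitely many constant systems. Spheres are two-sided, and by compactness sufficiently small thickenings preserve all the required disjointness.
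\end{proof}

\section{Laudenbach--Po\'enaru for smooth families}\label{sec:main}

In this section we prove the main theorem and its special case $\partial_-W=\emptyset$.

\begin{theorem}\label{thm:main}
Let $W$ be a compression body with $\partial_-W$ irreducible. Then the restriction map $\BDiff(W)\to\BDiff(\partial_+W)$ has a section.
\end{theorem}

\begin{theorem}\label{thm:handlebody}
For every handlebody $Y$, the restriction map $\BDiff(Y)\to\BDiff(\partial Y)$ has a section.
\end{theorem}

We first define fillings adapted to a thick system. We then show that such a filling is also adapted to every thick subsystem, and that families of adapted fillings extend over simplices. Together with Proposition \ref{prop:patchwork}, this lets us fill a bundle one simplex at a time. The gluing by inversions below is the classical connected sum of M\"obius structures \cite{Kulkarni}.

\subsection{Fillings adapted to a sphere system}

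A \emph{filling} of $M$ is a 4-manifold with corners $W$, with a decomposition
\[
\partial W=M\cup(\partial M\times I)\cup\partial_-W .
\]
We write $\partial_+W=M$. A filling of a bundle $E$ is a bundle $\W$ of fillings, with positive boundary $E$ and vertical boundary $\partial E\times I$.

Let $\phi$ be a thick system in $M$. An \emph{extension} of $\phi$ to $W$ is a collection $\Phi=\{\Phi_e\}$ of disjoint embeddings $\bA\to W$ with $\Phi_e^{-1}(\partial W)=A$ and $\Phi_e|_A=\phi_e$. Delete the 3-balls $\Phi_e(\{|x|=1\})$ and glue in half-balls $\eta_e^\pm\colon\bB\to W_\Phi$ by the formulas \eqref{eq:cap}, with $\Phi$ in place of $\phi$. This gives a filling $W_\Phi$ of $M_\phi$. The $\eta_e^\pm$ extend the $\beta_e^\pm$, and we again call them caps.

The construction is reversible. Suppose we have a filling of $M_\phi$ and disjoint embeddings $\eta_e^\pm$ of $\bB$ that extend the $\beta_e^\pm$ and meet the boundary only along $B$. Delete the sets $\eta_e^\pm(\{|x|\le1\})$, and for each $e$ glue in a copy of $\bA$ by
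\begin{equation}\label{eq:sum}
\Phi_e(x)=\eta_e^+(x)\quad(|x|>1),\qquad \Phi_e(x)=\eta_e^-(\iota x)\quad(|x|<1).
\end{equation}
This gives a filling of $M$ with an extension of $\phi$. Up to diffeomorphism, the operation \eqref{eq:sum} attaches a 1-handle with feet $\beta_e^\pm$. Both constructions apply to bundles, by Theorem \ref{thm:isotopy}.

\begin{definition}\label{def:structure}
A \emph{$\phi$-structure} on a filling $W$ consists of an extension $\Phi$ of $\phi$ and the following data for each component $V$ of $W_\Phi$, where $P=\partial_+V$ is required to be a component of $M_\phi$.
\begin{itemize}
\item[(a)] If $P\cong S^3$: a diffeomorphism $u\colon V\to\HH$, given up to composition with elements of $\Mob$, such that $u\circ\eta$ is M\"obius for every cap $\eta$ in $V$. We call $V$ \emph{round} and $u$ a \emph{chart}.
\item[(b)] If $P\not\cong S^3$: a diffeomorphism $u\colon V\to P\times I$ that is the identity on $P=P\times\{0\}$ and on $\partial P\times I$.
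\end{itemize}
A filling with a $\phi$-structure is a \emph{$\phi$-filling}.
\end{definition}

If $V$ is round and $\eta$ is one of its caps, there is exactly one chart with $u\circ\eta=\iota$. We call it the chart \emph{normalized at $\eta$}. Given a family $\phi$ of thick systems in a bundle, a family of $\phi$-structures on a filling is \emph{continuous} if $\Phi$, the normalized charts, and the maps in (b) vary continuously.

\begin{lemma}\label{lem:start}
A compression body $W$ with irreducible negative boundary has a $\phi$-structure for some thick system $\phi$ in $\partial_+W$.
\end{lemma}

\begin{proof}
After adding a cancelling pair of handles, we may assume that there is a 1-handle. Identify each 0-handle with $\HH$, and isotope the feet that lie on it to M\"obius embeddings of $B$. Extend these feet by their Poincar\'e extensions, and extend the feet on $N\times\{0\}$ to any disjoint half-balls. Attaching the 1-handles by \eqref{eq:sum} gives a manifold diffeomorphic to $W$, for which $W_\Phi$ is the union of $N\times I$ and copies of $\HH$. The middle spheres form a complete system because $N$ is irreducible. No component of $N$ is $S^3$, so we have the data of Definition \ref{def:structure}.
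\end{proof}

The next lemma is the source of coherence. The filling itself does not change when spheres are forgotten.

\begin{lemma}\label{lem:forget}
Let $\phi\subset\psi$ be thick systems. Every $\psi$-structure on a filling $W$ induces a $\phi$-structure on $W$. This operation takes continuous families to continuous families, and it is transitive for $\phi\subset\psi\subset\chi$.
\end{lemma}

\begin{proof}
Let $\Psi$ be the given extension of $\psi$, and let $\Phi\subset\Psi$ be the part extending $\phi$.

Suppose first that $\psi$ has just one additional member $\psi_e$. Its middle sphere lies in a component $P$ of $M_\phi$ and bounds a ball there. Hence the caps $\eta^\pm=\eta_e^\pm$ lie in two different components $V_\pm$ of $W_\Psi$, at least one of which is round. The component $V$ of $W_\Phi$ with $\partial_+V=P$ is obtained from $V_+\sqcup V_-$ by \eqref{eq:sum}. The other components are unchanged and keep their data.

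Precomposing $\Psi_e$ with $\iota$ interchanges the signs, so we may assume that $V_-$ is round. Let $u_-$ be its chart normalized at $\eta^-$. Then $V$ is the union of the closed pieces
\[
R_\pm=V_\pm\setminus\eta^\pm(\{|x|<1\}),
\]
and $u_-$ maps $R_-$ onto $\{x\in\HH:|x|\le1\}$. Define
\[
\theta\colon V\to V_+,\qquad \theta=\id\ \text{ on }R_+,\qquad\theta=\eta^+\circ u_-\ \text{ on }R_- .
\]
By \eqref{eq:sum} and the normalization, $\theta(\Psi_e(x))=\eta^+(x)$ for all $x\in\bA$. So $\theta$ is a diffeomorphism. We say that it \emph{absorbs} $V_-$ into $V_+$.

Now pull back the data $u_+$ of $V_+$ along $\theta$. In case (b), this means that we give $V$ the diffeomorphism
\[
\big((\theta|_P)^{-1}\times\id\big)\circ u_+\circ\theta\colon V\to P\times I.
\]
In case (a), we give $V$ the chart $u_+\circ\theta$. Caps of $V$ that come from $V_+$ are M\"obius in this chart. So is a cap $\eta$ that comes from $V_-$, because
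\[
u_+\circ\theta\circ\eta=(u_+\circ\eta^+)\circ(u_-\circ\eta).
\]

When both components are round, we could instead absorb $V_+$ into $V_-$. To compare the two choices, take $u_+$ with $u_+\circ\eta^+=\id$. The first choice gives the chart equal to $u_\pm$ on $R_\pm$, and the second gives the chart equal to $\iota\circ u_\pm$ on $R_\pm$. These define the same structure. The formulas show that the operation is continuous in families.

In general, forget the members of $\psi\setminus\phi$ one at a time. The intermediate systems are complete by Lemma \ref{lem:complete}. To see that the order does not matter, it is enough to show that two consecutive steps, forgetting $e$ and $f$, commute. Each of the two spheres separates in the manifold obtained after both are forgotten. So $e$ and $f$ either join disjoint pairs of components, in which case the claim is clear, or join three components in a chain.

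In a chain at most one component is not round, since the connected sum of the three positive boundaries is irreducible. Choose a component $V_1$ such that the other two are round, and absorb toward $V_1$ at each step. If $V_1$ is in the middle, the two absorptions take place in disjoint caps of $V_1$ and commute. Otherwise, say that $e$ joins $V_1$ to $V_2$ and $f$ joins $V_2$ to $V_3$, with $\eta_e^+$ in $V_1$ and $\eta_f^+$ in $V_2$. Let $u_2$ and $u_3$ be normalized at $\eta_e^-$ and $\eta_f^-$. In either order, the resulting diffeomorphism to $V_1$ is given on the three pieces by
\[
\id,\qquad \eta_e^+\circ u_2,\qquad \eta_e^+\circ u_2\circ\eta_f^+\circ u_3 .
\]
In either order the final data are pulled back from $V_1$ along this map, so they agree. Independence of the order gives transitivity.
\end{proof}

\subsection{Extending over a simplex}

The data in Definition \ref{def:structure} are governed by two spaces, which we now show to be weakly contractible. In both lemmas, $P$ is a connected 3-manifold and $\beta_1,\dots,\beta_r\colon B\to\Int P$ are disjoint embeddings, with $r\ge1$.

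\begin{lemma}\label{lem:round}
Suppose that $P\cong S^3$. Let $\mathcal R$ be the space of diffeomorphisms $f\colon P\to S^3$ such that $f\circ\beta_1=\iota|_B$ and every $f\circ\beta_i$ is M\"obius. Then $\mathcal R$ is weakly contractible.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the space of all diffeomorphisms $f\colon P\to S^3$ with $f\circ\beta_1=\iota|_B$. It is nonempty by the disk theorem, and contractible by Theorem \ref{thm:smale}. The complement of $\iota(B)$ in $S^3$ is the open ball $U=\{|x|<\frac12\}\subset\R^3$. By Theorem \ref{thm:isotopy}, the map $f\mapsto(f\circ\beta_2,\dots,f\circ\beta_r)$ is a fibration
\[
\mathcal G\to\mathcal E:=\Emb\big(\textstyle\bigsqcup_{r-1}B,\,U\big).
\]
The space $\mathcal R$ is the preimage of the subspace $\mathcal M\subset\mathcal E$ of embeddings that are M\"obius on each ball. It therefore suffices to show that $\mathcal M\to\mathcal E$ is a weak equivalence. We show that any map $(D^k,\partial D^k)\to(\mathcal E,\mathcal M)$ can be deformed into $\mathcal M$ through maps of pairs.

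Let $g\colon B\to U$ denote one component of an embedding in this compact family. First shrink $g(x)$ to $g(\delta x)$, for a small $\delta>0$ independent of the parameter. Next linearize it by
\[
x\longmapsto g(0)+t^{-1}\big(g(t\delta x)-g(0)\big),
\]
with $t$ running from $1$ to $0$. The result is $x\mapsto g(0)+Lx$, where $L=\delta\,dg_0$. Finally, write $L=OS$ with $O$ orthogonal and $S$ positive definite, and move $S$ along a straight line to $(\det S)^{1/3}\id$. The result is a similarity, which is M\"obius.

Each stage takes M\"obius embeddings to M\"obius embeddings. During the last two stages the image of $B$ stays within distance $C\delta$ of $g(0)$, where $C$ depends only on the compact family. So for small $\delta$ the balls remain disjoint and inside $U$.
\end{proof}

\begin{lemma}\label{lem:collar}
Let $\mathcal C$ be the space of disjoint embeddings $\eta_1,\dots,\eta_r\colon\bB\to P\times I$ that extend the $\beta_i\colon B\to P\times\{0\}$ and meet $\partial(P\times I)$ only along $B$. Then $\mathcal C$ is contractible.
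\end{lemma}

\begin{proof}
The images lie in $\Int P\times[0,1)$, which we identify with $\Int P\times[0,\infty)$. Write points of $\bB$ as $(y,s)$ with $s=x_4$, and write $\eta_i=(\eta_i',\eta_i'')$. The formula
\[
(y,s)\longmapsto\big(\eta_i'(y,ts),\,t^{-1}\eta_i''(y,ts)\big),\qquad 0<t\le1,
\]
defines a path in $\mathcal C$. It extends to $t=0$, continuously in $\eta$ and $t$, with value $(y,s)\mapsto(\beta_i(y),\lambda_i(y)s)$. Here $\lambda_i(y)=\partial_s\eta_i''(y,0)>0$. Thus $\mathcal C$ deformation retracts onto a copy of the nonempty convex set of $r$-tuples of positive smooth functions on $B$.
\end{proof}

\begin{proposition}\label{prop:extend}
Let $E\to\Delta$ be an $M$-bundle over a simplex, and let $\phi$ be a family of thick systems over $\Delta$. Every filling of $E|_{\partial\Delta}$ with a continuous family of $\phi$-structures extends to a filling of $E$ with a continuous family of $\phi$-structures.
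\end{proposition}

\begin{proof}
By Theorem \ref{thm:isotopy} we may assume that $E=\Delta\times M$ and that $\phi$ is constant. Cut and cap the given filling. For each component $P$ of $M_\phi$, with caps $\beta_1,\dots,\beta_r$, we obtain a filling $\mathcal V$ of $\partial\Delta\times P$ with families of caps $\eta_1,\dots,\eta_r$. It is enough to extend each $\mathcal V$, with its caps and its data, over $\Delta$. We can then reglue by \eqref{eq:sum}.

Suppose that $P\cong S^3$. The charts normalized at $\eta_1$ identify $\mathcal V$ with $\partial\Delta\times\HH$, and their restrictions to $P$ give a map $\partial\Delta\to\mathcal R$. This map determines the caps, since $u\circ\eta_i$ is the Poincar\'e extension of $u\circ\beta_i$. Extend it to a map $z\mapsto f_z$ on $\Delta$ by Lemma \ref{lem:round}. Take the bundle $\Delta\times\HH$, and identify its boundary over $z$ with $P$ by $f_z$. As caps, take the Poincar\'e extensions of the $f_z\circ\beta_i$, which are disjoint. This is the required extension.

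Suppose that $P\not\cong S^3$. The maps $u$ identify $\mathcal V$ with $\partial\Delta\times P\times I$, and the caps give a map $\partial\Delta\to\mathcal C$. Extend this map over $\Delta$ by Lemma \ref{lem:collar}, and take the bundle $\Delta\times P\times I$ with the resulting caps.
\end{proof}

\subsection{Filling a bundle}

Let $(Z_j,\phi_j)_{j\in J}$ be a patchwork for $E\to Z$. For a nonempty finite set $K\subset J$, put $Z_K=\bigcap_{j\in K}Z_j$ and $\phi_K=\bigcup_{j\in K}\phi_j$. By Lemma \ref{lem:complete}, $\phi_K$ is a family of thick systems over $Z_K$. For $z\in Z$, put $J(z)=\{j:z\in Z_j\}$.

\begin{definition}
A \emph{geometric filling} of $E$ consists of a filling $\W\to Z$, a patchwork, and a $\phi_{J(z)}$-structure on each fiber $\W_z$. We require that, for every $K$, the $\phi_K$-structures induced by Lemma \ref{lem:forget} form a continuous family over $Z_K$.
\end{definition}

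\begin{proposition}\label{prop:geometric}
Let $E\to Z$ be an $M$-bundle over a locally finite simplicial complex. Every geometric filling over a subcomplex of $Z$ extends to a geometric filling over $Z$.
\end{proposition}

\begin{proof}
We proceed by induction over skeleta. Since $Z$ is locally finite, the construction near any point is finished after finitely many steps. So it suffices to extend from $\partial\Delta$ to $\Delta$, where $\Delta$ is a simplex.

Extend the patchwork over $\Delta$ by Proposition \ref{prop:patchwork}. Triangulate $\Delta$ so that $\partial\Delta$ and the finitely many sets $Z_j\cap\Delta$ are subcomplexes. We extend the filling over the simplices $\tau\not\subset\partial\Delta$ of this triangulation, in order of increasing dimension.

On the interior of $\tau$ the set $J(z)$ has a constant value $K$, and $\tau\subset Z_K$. Over $\partial\tau$ we already have a filling, and its induced $\phi_K$-structures form a continuous family. Extend the filling and this family over $\tau$ by Proposition \ref{prop:extend}, and glue the new bundle to the old one along $\partial\tau$. Give the fibers over the interior of $\tau$ their new $\phi_K$-structures. The fibers over $\partial\tau$ keep the structures they had.

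It remains to check the continuity condition for a set $K'$. If $Z_{K'}$ meets the interior of $\tau$, then $K'\subset K$ and $\tau\subset Z_{K'}$. By Lemma \ref{lem:forget}, the $\phi_K$-structures over $\tau$ induce a continuous family of $\phi_{K'}$-structures. By transitivity, this family agrees over $\partial\tau$ with the one induced by the structures already there. So the $\phi_{K'}$-structures are continuous over each closed simplex of $Z_{K'}$ treated so far, and hence over their union.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $M=\partial_+W$. The group $\Diff(M)$ is separable, metrizable and locally contractible, so its homotopy groups are countable. Hence $\BDiff(M)$ can be modelled by a countable CW complex, and therefore by a connected locally finite simplicial complex $Z$ \cite[Theorem 1]{Milnor}.

Let $E\to Z$ be the universal $M$-bundle, and identify its fiber over a vertex $z_0$ with $M$. By Lemma \ref{lem:start}, $W$ gives a geometric filling over $z_0$. Extend it to a geometric filling $\W\to Z$ by Proposition \ref{prop:geometric}. Since $Z$ is connected, $\W$ is a $W$-bundle, so it is classified by a map $s\colon Z\to\BDiff(W)$. The composite of $s$ with the restriction map classifies $\partial_+\W=E$, and is therefore homotopic to the identity.
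\end{proof}

Theorem \ref{thm:handlebody} is the case $\partial_-W=\emptyset$.

\begin{remark}
The homotopy class of $s$ does not depend on the choices made. Indeed, by Proposition \ref{prop:geometric} any two geometric fillings of $E$ are the ends of a geometric filling of $E\times I$.
\end{remark}

\begin{remark}
For a closed 3-manifold the inclusion $\Diff\to\operatorname{Homeo}$ is a weak equivalence \cite{Cerf,Hatcher83}. So Theorem \ref{thm:handlebody} also gives a section of $B\!\operatorname{Homeo}(Y)\to B\!\operatorname{Homeo}(\partial Y)$. This recovers the theorem of \cite{BBSext} and extends it to non-orientable handlebodies.
\end{remark}

\subsection{Applications}

In this subsection, the base of a bundle is a connected locally finite simplicial complex.

\begin{corollary}
Let $W$ be as in Theorem \ref{thm:main}, let $M=\partial_+W$, and let $\Diff_M(W)$ be the subgroup of $\Diff(W)$ fixing $M$ pointwise. For every $i\ge0$ there is a split exact sequence
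\[
1\to\pi_i\Diff_M(W)\to\pi_i\Diff(W)\to\pi_i\Diff(M)\to1 .
\]
\end{corollary}

\begin{proof}
The section splits the long exact sequence of the map $\BDiff(W)\to\BDiff(M)$. In particular $\pi_0\Diff(W)\to\pi_0\Diff(M)$ is onto. By Theorem \ref{thm:isotopy}, the homomorphism $\Diff(W)\to\Diff(M)$ is then a surjective fibration with fiber $\Diff_M(W)$, and the claim follows.
\end{proof}

The next statement is a smooth counterpart of a corollary in \cite{BBSext}.

\begin{corollary}
Let $X$ be a closed 4-manifold, and let $X'$ be the complement of the interiors of disjoint handlebodies $Y_1,\dots,Y_m\subset X$. Then every $X'$-bundle is a subbundle of an $X$-bundle. In particular, there is a homomorphism $\pi_0\Diff(X')\to\pi_0\Diff(X)$ that sends the class of each diffeomorphism to the class of one of its extensions.
\end{corollary}

\begin{proof}
The fiberwise boundary of an $X'$-bundle is a bundle with connected fibers over a finite cover of the base. Over the preimages of a base vertex, fill it with the $Y_i$. Extend this filling by Lemma \ref{lem:start} and Proposition \ref{prop:geometric}, and glue it to the given bundle using fiberwise collars. Applied to the universal bundle, this gives a based map $\BDiff(X')\to\BDiff(X)$, which induces the homomorphism on fundamental groups.
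\end{proof}

For Kirby diagrams, take $X'=X_{(2)}$. For trisections, take the $Y_i$ to be slightly shrunken copies of the three sectors.

\begin{corollary}
Let $\mathcal D$ be a collection of disks in a handlebody $Y$, obtained by pushing the interiors of disjoint disks in $\partial Y$ into $Y$. Then $\BDiff(Y,\mathcal D)\to\BDiff(\partial Y,\partial\mathcal D)$ has a section.
\end{corollary}

\begin{proof}
The pair $(Y,\mathcal D)$ is the boundary connected sum of $(Y,\emptyset)$ with copies of the standard pair $(B^4,B^2)$. Remove a smaller concentric ball from each copy, leaving $(S^3,S^1)\times I$, and then remove $\nu(S^1)\times I$. What remains is a compression body $W$. Its positive boundary is the exterior of $\partial\mathcal D$ in $\partial Y$, and its negative boundary is a union of solid tori.

Given a bundle of pairs $(E,\mathcal L)$ with fiber $(\partial Y,\partial\mathcal D)$, remove a fiberwise tubular neighborhood $\nu$ of $\mathcal L$. Fill the rest with a $W$-bundle by Proposition \ref{prop:geometric}, starting from $W$ itself over a base vertex. Glue $(\nu,\mathcal L)\times I$ to the vertical boundary. The negative boundary is now a bundle of unknotted pairs $(S^3,S^1)$ over a finite cover of the base. The inclusion $O(2)\times O(2)\to\Diff(S^3,S^1)$ is a homotopy equivalence \cite[Appendix]{Hatcher83}, so this bundle bounds a linear $(B^4,B^2)$-bundle. Gluing that in gives a $(Y,\mathcal D)$-bundle with boundary $(E,\mathcal L)$.
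\end{proof}

\begin{corollary}
Let $Y$ be a handlebody. Every $\partial Y$-bundle $E$ bounds a $Y$-bundle whose fibers carry a continuous family of complete hyperbolic metrics on their interiors, with conformal boundary the fibers of $E$. In particular, $E$ has a fiberwise conformally flat structure.
\end{corollary}

\begin{proof}
Take a geometric filling. All components in Definition \ref{def:structure} are round, since $\partial_-Y=\emptyset$. The charts $u$ and the maps $\Phi_e^{-1}$ give each fiber an atlas with values in $\HH$ and transition maps in $\Mob$. The operation of Lemma \ref{lem:forget} does not change the maximal such atlas. So these structures vary continuously over each $Z_j$, and hence over the base. The metric $|dx|^2/x_4^2$ is $\Mob$-invariant and pulls back to the interior of each fiber. It is complete because the fiber is compact and its boundary is at infinite distance.
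\end{proof}

\section{Compression bodies with reducible negative boundary}\label{sec:sharp}

We now show that irreducibility cannot be dropped from Theorem \ref{thm:main}.

\begin{theorem}\label{thm:sharp}
Let $W$ be a compression body, and suppose that no boundary component of $\partial_+W$ is a sphere or a projective plane. The following are equivalent.
\begin{enumerate}
\item The map $\BDiff(W)\to\BDiff(\partial_+W)$ has a section.
\item Every diffeomorphism of $\partial_+W$ extends over $W$.
\item Either $\partial_-W$ is irreducible or $W\cong\partial_+W\times I$.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $M=\partial_+W$. That (3) implies (1) is Theorem \ref{thm:main}, together with the homomorphism $f\mapsto f\times\id$ in the product case. If (1) holds, then $\pi_0\Diff(W)\to\pi_0\Diff(M)$ is onto, and (2) follows by isotopy extension.

Suppose that (3) fails. Let $N_1,\dots,N_n$ be the components of $\partial_-W$, with $N_1$ reducible. Then $M$ is the connected sum of the $N_i$ and some number $r\geq 0$ of $S^2$-bundles over $S^1$, and
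\[
\pi_1(M)\cong\pi_1(W)=G_1*\dots*G_n*F_r,\qquad G_i=\pi_1(N_i).
\]
An element of $\Diff(W)$ permutes the $N_i$, so it permutes the conjugacy classes of the $G_i$. We will find a diffeomorphism $h$ of $M$ such that $h_*(G_1)$ is conjugate to no $G_i$.

By the Poincar\'e conjecture \cite{MT}, a simply connected 3-manifold with no spherical boundary component is $S^3$. In particular every $G_i$ is nontrivial. Write $M=N_1\#M'$, so that $\pi_1(M)=G_1*C$ with $C=\pi_1(M')$. If $n=1$ and $r=0$, then all the handles cancel and $W$ is a product. Hence $C\ne1$. The manifold $N_1$ is either a nontrivial connected sum or an $S^2$-bundle over $S^1$ \cite[Chapter 3]{Hempel}.

\medskip\noindent{\bf Case 1: $N_1=Q\#Q'$, with neither summand $S^3$.}
Both summands have nontrivial fundamental group. Choose nontrivial elements $b\in\pi_1(Q')$ and $c\in C$. The commutator $w=bcb^{-1}c^{-1}$ preserves orientation and does not lie in $G_1$. Slide the summand $Q$ around a loop in $Q'\#M'$ representing $w$. With the appropriate direction of slide, this gives a diffeomorphism $h$ such that $h_*$ is the identity on $\pi_1(Q')*C$ and is conjugation by $w$ on $\pi_1(Q)$.

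In a free product, $gG_ig^{-1}\cap G_1\ne1$ forces $i=1$ and $g\in G_1$. The group $h_*(G_1)$ contains $\pi_1(Q')$, so if it were conjugate to some $G_i$ it would equal $G_1$. It also contains $w\pi_1(Q)w^{-1}$, so we would get $w\in G_1$, a contradiction.

\medskip\noindent{\bf Case 2: $N_1$ is an $S^2$-bundle over $S^1$.}
We claim that $C$ has a nontrivial orientation-preserving element $c$. If not, then $M'$ is non-orientable and $C\cong\mathbb Z/2$. The universal cover of $M'$ is then compact, so every component of $\partial M'$ is a sphere or a projective plane. By hypothesis, $M'$ is therefore closed. But a closed non-orientable 3-manifold has positive first Betti number, because its Euler characteristic is zero. This proves the claim.

Now $M$ is obtained from $M'$ by deleting two balls and gluing in $S^2\times I$. Slide one of the two balls around a loop representing $c$. This gives a diffeomorphism $h$ with $h_*(a)=ac$, for a suitable generator $a$ of $G_1\cong\mathbb Z$ and a suitable direction of slide. The word $ac$ is cyclically reduced of length two in $G_1*C$, so it is conjugate into neither $G_1$ nor $C$. Since $G_2,\dots,G_n\subset C$, the group $h_*(G_1)$ is conjugate to no $G_i$.

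\medskip
In both cases $h$ does not extend over $W$, so (2) fails.
\end{proof}

\begin{remark}
The hypothesis on the boundary of $\partial_+W$ is used only to show that (2) implies (3). We have not determined which additional compression bodies satisfy (2) when spheres and projective planes are allowed in that boundary.
\end{remark}

\end{document}
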